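\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbf R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\title{Blowing-up, moduli and triangulations\\ of definable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A semialgebraic map, or a map definable in an o-minimal structure, has no moduli under base change, up to definable homeomorphisms, if and only if its germs along each fiber fall into finitely many right equivalence classes. The same local condition characterizes the maps with the stratified covering homotopy property and, over targets of dimension two, the triangulable maps. We also give a necessary and sufficient condition for triangulability in all dimensions.
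\end{abstract}

\maketitle

\section{Introduction}

Fix an o-minimal structure on the real field, for example the semialgebraic sets. \emph{All sets, maps, homeomorphisms, isotopies and families are definable in this structure.} Maps are continuous, but a family is continuous in its parameter only when we say so. Let $X$ and $Y$ be locally closed subsets of Euclidean spaces and $f:X\to Y$ a map, not necessarily proper. Set $X_y=f^{-1}(y)$. Two maps have the same {\it topological type} if they differ by homeomorphisms of the sources and of the targets. A {\it triangulation} of a set identifies it with a union of open simplexes of a finite simplicial complex. The map $f$ is {\it triangulable} if, for some triangulations of $X$ and $Y$, it is the restriction of a simplicial map. A {\it Thom map} is a $C^1$ map which has a Whitney stratification satisfying Thom's condition $(a_f)$. Shiota proved the following theorem, in \cite{S2} for proper maps, where it was conjectured by Thom, and in \cite{S3} in general.

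\begin{thm}\label{shiota}
A Thom map between closed subsets of Euclidean spaces is triangulable.
\end{thm}

Thom \cite{T1} had found a family of polynomial maps with a continuum of topological types, and he traced these moduli to blowing-up. Condition $(a_f)$ was designed to exclude blowing-up, and it is the hypothesis of his second isotopy lemma \cite{T2}. Families of functions have finitely many types \cite{F,BS,C}, while moduli already occur for maps $\R^3\to\R^2$ \cite{N}; see the survey \cite{E}. Sabbah \cite{Sa} and Teissier \cite{Te} obtained condition $(a_f)$ and triangulations, respectively, after blowing up the target.

Condition $(a_f)$ is only sufficient for these conclusions, and it is not invariant under homeomorphisms. So which maps have no moduli, and which are triangulable? We answer by an intrinsic definition of blowing-up.

Call two points $x,x'$ of a fiber {\it right equivalent} if there is a homeomorphism $h$ from a neighborhood of $x$ in $X$ onto one of $x'$ with $h(x)=x'$ and $f\circ h=f$. We say $f$ {\it has no blowing-up} if each fiber contains only finitely many right equivalence classes.

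Given a triangulation of $Y$, let $R\subset Y^2$ be the set of pairs of points lying in the same open simplex. A {\it transport} is a family of homeomorphisms $T_{y,y'}:X_y\to X_{y'}$, $(y,y')\in R$, such that $T_{y,y}=\id$ and both $T_{y,y'}(x)$ and $T_{y,y'}^{-1}(x)$ are continuous in $(y,y',x)$ over the whole of $R$. A transport exists if and only if the following covering homotopy property holds: for every homotopy $g:Z\times[0,1]\to Y$ which keeps each point in one open simplex, the pull-back $g^*f$ is trivial along $[0,1]$. (Use $T_{g(z,0),g(z,s)}$ in one direction. In the other, apply the property to the segments from $y$ to $y'$ and normalize on the diagonal.) This is the conclusion of the second isotopy lemma, required for all base changes at once.

\begin{thm}\label{main}
The following conditions are equivalent.
\begin{enumerate}
\item $f$ has no blowing-up.
\item Each fiber contains only countably many right equivalence classes.
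\item $f$ admits a transport over some triangulation of $Y$.
\item For every family of maps $g_a:Z_a\to Y$, the pull-backs $g_a^*f:Z_a\times_YX\to Z_a$ have only finitely many topological types.
\end{enumerate}
If they fail, there is a family $g_a$, $a\in(1,2]$, whose pull-backs have pairwise different topological types.
\end{thm}

The finiteness theorem for functions extends to these maps.

\begin{thm}\label{finite}
Let $Y\to A$ be a map, and let $f_a$ be the restriction of $f$ over the fiber at $a\in A$. The set of $a$ for which $f_a$ has no blowing-up is definable, and these $f_a$ have only finitely many topological types.
\end{thm}

We call a transport {\it flat} if $T_{y',y''}\circ T_{y,y'}=T_{y,y''}$.

\begin{thm}\label{tri}
\begin{enumerate}
\item $f$ is triangulable if and only if it admits a flat transport over some triangulation of $Y$.
\item If $f$ has no blowing-up, then $Y$ has a triangulation such that $f$ is triangulable over the closure in $Y$ of each simplex.
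\item If $\dim Y\le2$, then $f$ is triangulable if and only if it has no blowing-up.
\end{enumerate}
\end{thm}

In particular a triangulable map has no blowing-up. Hence the triangulable polynomial maps $\R^m\to\R^n$ of degree at most $d$ have finitely many topological types, and they can be triangulated with a number of simplexes bounded in terms of $m,n,d$.

The map $(x,y)\mapsto(x,xy)$ has blowing-up in our sense, since small neighborhoods of $(0,c)$ are mapped into thin sectors around the line of slope $c$. On the other hand, the projection of $\{(a,b,x,z):z=|ax+b|\}$ to the $(a,b)$-plane is a trivial bundle and has no blowing-up. It is not a Thom map, because the crease $\{ax+b=z=0,\ a\ne0\}$ has finite fibers and its closure contains the fiber over the origin.

When $\dim Y\ge3$ we do not claim that a map with a transport has a flat one. Also, the last assertion of theorem \ref{main}, like the others, concerns definable homeomorphisms only.

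\section{Degenerations}

A {\it marked set} is a set with a finite list of subsets, its {\it marks}. Isomorphisms, isotopies, trivializations and triangulations of marked sets respect the marks. Subsets, products and pull-backs inherit them. An isotopy starts at the identity, $I=[0,1]$, and $|u-v|$ is the uniform distance between maps.

From \cite{D} we use cell decomposition, definable choice, Hardt triviality, the Tietze theorem and partitions of unity. We also use the fact that a bounded family of maps is continuous over each cell of some partition of the parameter set. We need two further results.

\smallskip\noindent
(H) {\it Isomorphic compact polyhedra, marked by subpolyhedra, are PL isomorphic} (\cite{S1}; \cite[Theorem 2.1]{S4}).

\smallskip\noindent
(F) {\it A function on a compact marked set becomes PL after a triangulation of the set} (\cite{C}; \cite[Theorem 2.2]{S4}). This holds over every real closed field, so the compactness argument of \cite{C} gives the following version for families. {\it Let $t_b:M_b\to I$ be a family of functions on compact marked sets. The parameter set has a partition into cells, on each of which there are a point $c$ and continuous families of isomorphisms $\Theta_b:M_c\to M_b$ and increasing homeomorphisms $\lambda_b$ of $I$ with $\Theta_c=\id$ and $t_b\Theta_b=\lambda_bt_c$.}

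\smallskip
Two points of a compact marked set have the same {\it local type} if the germs of the set at them are isomorphic. There are finitely many local types, each a union of open simplexes of any triangulation. The frontier of a type is a union of types of smaller dimension, so the closures of the types determine the types. For polyhedra, PL isomorphisms of germs give the same local types: apply (H) to compact neighborhoods.

Until the end of the proof of lemma \ref{product} we work in the PL category, with subpolyhedra as marks. We use uniqueness of links and of derived neighborhoods, bicollars on frontiers of derived neighborhoods, and the theorem that local collars give a collar \cite{RS}. The usual simplicial proofs respect marks.

Suppose the local type of $x$ has dimension $d$. By looking at a $d$-simplex of the type, we see that the germ at $x$ is that of $\R^d\times\operatorname{cone}(L)$, where $\R^d\times\{\text{vertex}\}$ corresponds to the type. Hence the link of $x$ is a join $S^{d-1}*L$. We call $S^{d-1}$ its {\it intrinsic sphere}.

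Call a marked polyhedron {\it good} if the germ at each $x$ has the form $\R^d\times\operatorname{cone}(L)$, with $\R^d\times\{\text{vertex}\}$ the intersection of the marks containing $x$. A polyhedron marked by the closures of the local types of any marking is good. Goodness is equivalent to the following condition on a triangulation: the link of each simplex is a join $S*L$, where $S$ is a sphere and is the link in the intersection of the marks containing the simplex. Indeed, this link can be computed in the product chart, at a point where the simplex is linear in the chart. It follows that links in a good polyhedron are good.

The next two lemmas belong to Akin's theory of homogeneous collapsing and isotopy of polyhedra \cite{A}. We prove them in the form we need.

\begin{lem}\label{collapse}
Let $A'\subset A$ be subpolyhedra of a compact marked polyhedron $P$. Suppose $A$ collapses to $A'$ and each elementary collapse removes points of a single local type of $P$. Then an automorphism of $P$ carries a derived neighborhood of $A'$ onto one of $A$.
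\end{lem}

\begin{proof}
We use induction on $\dim P$. A collapse is simplicial in a suitable triangulation \cite[Chapter 3]{Z}. So we can assume that $A-A'$ consists of an open simplex $\sigma$ and a free open face $\tau$ of the same local type. In the second barycentric subdivision, the neighborhood of $A$ is obtained from that of $A'$ by adding the star of the barycenter $\hat\sigma$ and then that of $\hat\tau$. Let $v$ be either barycenter, $B$ its link, and $N_1\subset N_2=N_1\cup(v*B)$ the derived neighborhoods before and after the addition.

Identify $B$ pseudo-radially with the link in the first subdivision. Then $N_1\cap B$ is a derived neighborhood of a ball, namely $\partial\sigma-\tau$ if $v=\hat\sigma$ and $\hat\sigma*\partial\tau$ if $v=\hat\tau$. This ball lies in the intrinsic sphere, whose points all have the same local type in $B$. By induction, an automorphism of $B$ carries $N_1\cap B$ onto a derived neighborhood of a point of this sphere. Hence we can write
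$$B=\{0,1\}*L',\qquad N_1\cap B=\{0\}*L',\qquad v*B=[0,1]*L'.$$
Take an inner collar on the frontier of $N_1$ and an outer collar on that of $N_2$. Within them, enlarge $v*B$ to a copy of $[-1,2]*L'$ which meets $N_i$ in $[-1,i-1]*L'$ and whose frontier in $P$ lies in $\{-1,2\}*L'$. A homeomorphism of $[-1,2]$ which fixes the ends and sends $0$ to $1$ induces an automorphism of $P$ carrying $N_1$ onto $N_2$.
\end{proof}

A polyhedron $V$ with disjoint subpolyhedra $V_0,V_1$, its {\it ends}, is a {\it product} for a list of marks if $(V;V_0,V_1)$ is isomorphic to $(V_0\times I;V_0\times0,V_0\times1)$ for this list.

\begin{lem}\label{product}
Let $\cC,\cD$ be lists of subpolyhedra of a compact polyhedron $V$ with ends, and let $E\in\cC$ contain all members of $\cD$. Assume that $V$ is a product for $\cC$, that $V_0$ is good for $\cC$, and that $E$ is a product for $\cC\cup\cD$. Then $V$ is a product for $\cC\cup\cD$.
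\end{lem}

\begin{proof}
We use induction on $\dim V$, starting from $V=\emptyset$. Call the arcs of the product structure of $E$ {\it tracks}. Let $x\in E$, and let $B$ and $B_E$ be its links in $V$ and $E$.

Suppose first that $x\notin V_0\cup V_1$. The track through $x$ gives two points $a,b\in B$. For $\cC$, the link $B$ is the suspension of a link $B_0$ in $V_0$. By goodness it is a join $S*L$, where the sphere $S$ is the intersection of the marks. The track lies in every member of $\cC$ containing $x$, so $a,b\in S$. After a homeomorphism of $S$ we can take $a,b$ as the poles of the suspension. For $\cC\cup\cD$, the link $B_E$ is also a suspension with poles $a,b$.

Remove from $B$ the interiors of derived neighborhoods of $a$ and $b$. What remains is a product for $\cC$ with good end $B_0$, and its intersection with $B_E$ is a product for $\cC\cup\cD$. By induction it is a product for $\cC\cup\cD$. Hence $B$ is a suspension with poles $a,b$ for this list.

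If $x\in V_0\cup V_1$, the same argument applies with a disc in place of $S$ and one interior point $a$ of the disc. It shows that $B$ is a cone with vertex $a$ over the link of $x$ in the end.

From now on use all the marks $\cC\cup\cD$. We have shown that $V$ is locally a product along each track, including at its end points. In particular $V_0$ and $V_1$ are locally collared, hence collared. Attach $V_1\times[1,2]$ to $V$ along $V_1$, and add $V_0$ to the marks. In the resulting polyhedron the local type is constant on each track minus its initial point. The same is true for those arcs of the $\cC$-product structure which lie outside $E$.

Collapse $V$ to $V_0\cup E$ along the latter arcs, and then to $V_0$ along the tracks, one prism at a time. Choose the prisms so that their tops are compatible with the local types on $V_1$. Then lemma \ref{collapse} applies. A derived neighborhood of $V$ is a copy of $V$ with frontier $V_1$, and a derived neighborhood of $V_0$ is a collar. So $V$ is a product.
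\end{proof}

We return to the definable category. A {\it degeneration} is a compact marked set $M$ with a function $t\ge0$, considered as a germ along its {\it special fiber} $F=t^{-1}(0)$. We always count $F$ as a mark. An isomorphism of degenerations is an isomorphism of such germs which carries fibers onto fibers.

Suppose $t$ is linear on the simplexes of a triangulation of $M$. Then a homeomorphism $\mu$ of $F$ which preserves each simplex extends to an automorphism of the degeneration by
$$(1-r)x_0+rx_1\longmapsto(1-r)\mu(x_0)+rx_1.\leqno(*)$$
Here $x_0\in F$, and $x_1$ lies in the opposite face of a simplex.

\begin{prop}\label{ext}
Let $\phi_s$ be an isotopy of the special fiber of a degeneration $M$ which keeps each point in its local type in $M$. Then $\phi_1$ extends to an automorphism of the degeneration.
\end{prop}

\begin{proof}
Triangulate $t$ by (F), and let $\kappa$ run over the closed simplexes of $F$. Set $V=M\times I$ and $E=F\times I$. Let $\cC$ consist of $E$ and the products with $I$ of the closures of the local types of $M$. Let $\cD$ consist of the sets $\bigcup_s\phi_s(\kappa)\times\{s\}$. Triangulate $V$ compatibly with these sets and with its ends. By (H) the hypotheses of lemma \ref{product} hold in this triangulation. Comparing the two ends, we get an automorphism $g$ of the marked set $M$ with $g(\kappa)=\phi_1(\kappa)$ for all $\kappa$.

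By (F) and (H) we can precompose $g$ with an automorphism preserving each $\kappa$ so that $t\circ g$ becomes PL. Subdivide so that $t$ and $t\circ g$ are both linear on simplexes. They have the same zero set. Hence for small $\delta$ the cell complexes cut out of the subdivision by $t\le\delta$ and by $t\circ g\le\delta$ are combinatorially isomorphic, and all their vertices are at levels $0$ and $\delta$. Triangulate both in the same way without new vertices. The resulting simplicial isomorphism transforms one function into the other, and it preserves the marks and each $\kappa$. So we can assume $t\circ g=t$ near $F$. Finally, $g^{-1}\phi_1$ preserves each $\kappa$ and extends by $(*)$.
\end{proof}

\section{Specializations}

We use Valette's regular vector theorem \cite{V} in the following form.

\smallskip\noindent
(V) {\it For a family of subsets of $\R^m$ with empty interiors, there is a uniformly bi-Lipschitz family of homeomorphisms of $\R^m$ which carries them into the graphs of finitely many uniformly Lipschitz families of functions $\xi_1\le\dots\le\xi_k$ on $\R^{m-1}$.}

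\smallskip
The proof of the next lemma follows the method of Lipschitz triangulations due to Valette; compare \cite{Cz}.

\begin{lem}\label{equi}
Let $X_a\subset\R^m$ be a bounded family of compact marked sets, all isomorphic to $L$. Then there is an equicontinuous family of isomorphisms $u_a:L\to X_a$.
\end{lem}

\begin{proof}
It suffices to prove the following by induction on $m$. Given finitely many bounded families of subsets of $\R^m$, there are, after a finite partition of the parameter set, a finite complex $K$ and a bounded, uniformly Lipschitz family of imbeddings $|K|\to\R^m$ such that each given set is the image of a fixed union of open simplexes.

The case $m=0$ is trivial. By (V) we can assume that the sets lie in $(-c,c)^m$ and that their boundaries lie in the graphs of uniformly Lipschitz functions $-c=\xi_0\le\dots\le\xi_k=c$. We omit the parameter $a$. Apply the induction hypothesis to $[-c,c]^{m-1}$, to its subsets $\{\xi_i=\xi_{i+1}\}$, and to the projections of the intersections of the graphs with the given sets. We get $g:|K|\to[-c,c]^{m-1}$. After a further partition and a barycentric subdivision, the zero set of $d_i=(\xi_{i+1}-\xi_i)\circ g$ is a fixed full subcomplex.

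Let $\delta_i$ be linear on simplexes, equal to $0$ at the vertices of this subcomplex and to $1$ at the others. Then $d_i\le C\delta_i$ for a constant $C$ independent of $a$. Set $\eta_i=\sum_{j<i}\delta_j$. Map the polyhedron $\{(x,t):0\le t\le\eta_k(x)\}$ onto the cube by
$$(x,\ \eta_i(x)+r\delta_i(x))\longmapsto(g(x),\ \xi_i(g(x))+rd_i(x)),\qquad 0\le r\le1.$$
This is a homeomorphism. It is uniformly Lipschitz because the gradient of $r$ is $O(1/\delta_i)$ on each cell. Each given set is a union of images of open cells, and a last partition makes these unions independent of $a$.
\end{proof}

Consider in particular a bounded family $X_t$ which is trivial over $(0,1]$. Then $u_t$ is continuous for small $t$ and converges uniformly as $t\to0$. Continuing it by a trivialization, we get a trivialization over $(0,1]$ which extends to a continuous family of maps on $I$. We call it a {\it convergent trivialization}. Over an open interval we can do this at both ends.

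Now let $Y$ be compact, $X\subset Y\times\R^m$ a compact marked set and $f$ the projection. We regard the fibers as subsets of $\R^m$. A triangulation of $Y$ is {\it adapted} if $X$ is trivial over each open simplex. For each open simplex $\sigma$ of an adapted triangulation, fix $u_y:L\to X_y$, $y\in\sigma$, as in lemma \ref{equi}.

A {\it specialization} from $\sigma$ at $y\in\overline\sigma$ is a uniform limit $p:L\to X_y$ of maps $u_{y_k}$ with $y_k\to y$. The pairs $(y,p)$ form a family, because the Hausdorff limits of a definable family of compact sets do \cite{LS}. By definable choice, each specialization is the limit of $u_{\gamma(t)}$ along an arc $\gamma$ with $\gamma(0)=y$ and $\gamma(t)\in\sigma$ for $t>0$. Conversely every such arc gives a specialization.

For a map $p:L\to F$ between compact marked sets, not required to respect the marks, let $M(p)$ be its mapping cylinder. It is a degeneration with special fiber $F$ and other fibers $L$. If $p$ is the specialization along $\gamma$, then $\gamma^*X$ is isomorphic to $M(p)$ by an isomorphism which is the identity on $X_y$.

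Write $p\approx p'$ if there is a family $h_t$, $t>0$, of automorphisms of $L$ such that $p'h_t\to p$ uniformly as $t\to0$. This is an equivalence relation. An automorphism $\theta$ of $F$ extends to an isomorphism of degenerations $M(p)\to M(p')$ if and only if $\theta p\approx p'$. The $h_t$ are the restrictions of the extension to the fibers.

\begin{lem}\label{fin}
Let $\cQ$ be a family of maps $L\to F$ such that $\phi_1q\approx q$ for every $q\in\cQ$ and every isotopy $\phi$ of the marked set $F$. Then there are a finite set $\cQ_0\subset\cQ$ and a family $\mathcal H$ of automorphisms of $L$ such that
$$\inf\{|qh-q_0|:h\in\mathcal H,\ q_0\in\cQ_0\}=0\quad\text{for all }q\in\cQ.$$
\end{lem}

\begin{proof}
Write $\cQ=\{q_b\}$ and apply (F) to the $M(q_b)$. On each cell we get a member $q_0$ and families of automorphisms $\theta_b$ of $F$ and $h_{b,t}$ of $L$ with $q_bh_{b,t}\to\theta_bq_0$ as $t\to0$. The cell is connected, so each $\theta_b$ is the end of an isotopy. By hypothesis it extends to an automorphism of $M(q_0)$.

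These extensions can be chosen in a definable family. Triangulate the degeneration $M(q_0)$, and let $\kappa$ run over the simplexes of $F$. Apply (F) to $M(q_0)$ with the additional marks $\theta_b(\kappa)$. On each new cell we get a point $c$ and automorphisms $\Theta_b$ of $M(q_0)$ with $\Theta_b\theta_c(\kappa)=\theta_b(\kappa)$. Thus $\theta_b=\Theta_b\theta_c\mu_b$, where $\mu_b$ preserves each $\kappa$. Extend the single map $\theta_c$ by hypothesis, and extend $\mu_b$ by $(*)$.

We obtain a family $h'_{b,t}$ with $q_0h'_{b,t}\to\theta_bq_0$. Then $q_bh_{b,t}(h'_{b,t})^{-1}\to q_0$.
\end{proof}

The proof of theorem \ref{main} goes through the following condition at a point $y\in Y$.

\smallskip\noindent
(E) {\it For every arc $\gamma$ starting at $y$ and every isotopy $\phi$ of the marked set $X_y$, the map $\phi_1$ extends to an automorphism of the degeneration $\gamma^*X$.}

\smallskip
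If there is no blowing-up, we will achieve (E) by adding marks. The difficulty is that (E) concerns one arc at a time, whereas a transport must be continuous in all directions at once. By lemma \ref{fin}, all fibers near a given simplex are approximated by finitely many models. We construct a discontinuous transport from these models, with an error which tends to zero at the simplex, and then make it continuous.

\section{Lifts of homotopies}

Keep the compact marked set $X\subset Y\times\R^m$ and an adapted triangulation of $Y$. Let $g:Z\times I\to Y$ be a map such that each path $g(z,\cdot)$ lies in one open simplex. A {\it lift} of $g$ over $Z_0\subset Z$ is a continuous family of isomorphisms $\phi_{z,s}:X_{g(z,0)}\to X_{g(z,s)}$, $(z,s)\in Z_0\times I$, with $\phi_{z,0}=\id$. The inverses are then continuous by compactness.

\begin{prop}\label{lift}
If {\rm(E)} holds on the image of $g$, then every lift $\phi$ over a closed subset $Z_0$ of $Z$ extends to a lift over $Z$.
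\end{prop}

\begin{proof}
Treating the simplexes in order of increasing dimension, we can assume that $g$ maps $(Z-Z_0)\times I$ into one open simplex $\sigma$. Let $w_y:L\to X_y$ be a trivialization over $\sigma$. If $Z_0=\emptyset$, it gives a lift. Otherwise set $\rho(z)=\dist(z,Z_0)$, and extend $\phi_{z,s}(x)$ to a map $\tilde\phi:Z\times I\times\R^m\to\R^m$. The {\it error} of a lift $\Phi_z$ over one point $z$ is
$$e(\Phi_z)=\max\{|\Phi_{z,s}(x)-\tilde\phi(z,s,x)|:s\in I,\ x\in X_{g(z,0)}\}.$$
We need a lift over $Z-Z_0$ whose error tends to $0$ at every point of $Z_0$.

Let $(z_k,r_k,s_k)\to(z,r,s)$ with $z\in Z_0$. We say that isomorphisms $\Psi_k:X_{g(z_k,r_k)}\to X_{g(z_k,s_k)}$ {\it tend to $\phi$} if, along any subsequence,
$$x_k\to x\quad\text{implies}\quad\Psi_k(x_k)\to\phi_{z,s}\phi_{z,r}^{-1}(x).$$
This property passes to composites of a bounded number of factors, as we see by taking subsequences on which the intermediate times converge. For lifts $\Phi_{z_k}$, the errors tend to $0$ if and only if all sequences $\Phi_{z_k,s_k}\Phi_{z_k,r_k}^{-1}$ tend to $\phi$.

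\smallskip
{\it Step 1. Approximation by finitely many models.} Fix an open face $\tau$ of $\sigma$, possibly $\sigma$ itself, such that $Z_\tau=\{z\in Z_0:g(z,0)\in\tau\}$ is not empty. Let $\psi_y:F\to X_y$ be a trivialization over $\tau$, and set
$$\chi_{z,s}=\phi_{z,s}\psi_{g(z,0)}:F\to X_{g(z,s)}\quad\text{for }z\in Z_\tau.$$
Let $\cQ$ consist of the maps $\chi_{z,s}^{-1}p$, where $(z,s)\in Z_\tau\times I$ and $p$ is a specialization from $\sigma$ at $g(z,s)$. By (E), lemma \ref{fin} applies and gives $\cQ_0$ and $\mathcal H$. For $z\in Z-Z_0$ choose $\nu(z)\in Z_\tau$ with $|\nu(z)-z|\le2\dist(z,Z_\tau)$, and set
$$d(z,s)=\inf\{|u_{g(z,s)}h-\chi_{\nu(z),s}q_0|:h\in\mathcal H,\ q_0\in\cQ_0\}.$$

We claim that $d(z_k,s_k)\to0$ whenever $(z_k,s_k)\to(z,s)\in Z_\tau\times I$. By equicontinuity we can assume that $u_{g(z_k,s_k)}$ converges. Its limit is $\chi_{z,s}q$ for some $q\in\cQ$. Also $\chi_{\nu(z_k),s_k}\to\chi_{z,s}$. Hence
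$$\limsup d(z_k,s_k)\le|\chi_{z,s}qh-\chi_{z,s}q_0|\quad\text{for all }h\in\mathcal H,\ q_0\in\cQ_0.$$
The right side has infimum $0$, which proves the claim.

By definable choice there are isomorphisms $v_{z,s}:L\to X_{g(z,s)}$ and elements $q_{z,s}\in\cQ_0$ with
$$|v_{z,s}-\chi_{\nu(z),s}q_{z,s}|\le d(z,s)+\rho(z).$$

\smallskip
{\it Step 2. Lifts which need not be continuous in $z$.} For each $z$ there is a finite set in $I$, containing $0$ and $1$ and of bounded cardinality, off which $v_{z,s}$ is continuous in $s$ and $q_{z,s}$ is locally constant. Surround its points by disjoint closed {\it short} intervals of length less than $\rho(z)$. Choose them so small that $w_{g(z,s)}w_{g(z,r)}^{-1}$ moves points by less than $\rho(z)$ when $r,s$ lie in one of them. Call the closures of the complementary intervals {\it long}. Define $\Phi_{z,s}$ by composing, from left to right along $I$, the maps $w_{g(z,s)}w_{g(z,r)}^{-1}$ on short intervals and $v_{z,s}v_{z,r}^{-1}$ on long ones.

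Let $z_k\to z\in Z_\tau$. The short factors clearly tend to $\phi$. For a long factor write $x_k=v_{z_k,r_k}(l_k)$. We can assume that $l_k\to l$ and that the model $q_0\in\cQ_0$ on the interval does not depend on $k$. Then
$$x_k\to\chi_{z,r}q_0(l),\qquad v_{z_k,s_k}(l_k)\to\chi_{z,s}q_0(l).$$
So the long factors also tend to $\phi$, and $e(\Phi_{z_k})\to0$.

Do this for each $\tau$, and for each $z$ keep a lift with the smallest error. We obtain a family $\Phi_z$, $z\in Z-Z_0$, whose error tends to $0$ at every point of $Z_0$.

\smallskip
{\it Step 3. Patching.} Partition $Z-Z_0$ into cells $C_1,\dots,C_N$ over which $\Phi$ is continuous. Let $\beta_j:O_j\to C_j$ be a retraction of an open neighborhood of $C_j$ in $Z-Z_0$. For $z\in O_j$ and $z'=\beta_j(z)$ set
$$\Phi^j_{z,s}=w_{g(z,s)}w_{g(z',s)}^{-1}\,\Phi_{z',s}\,w_{g(z',0)}w_{g(z,0)}^{-1}.$$
This is a lift over $O_j$. Shrink $O_j$ so that $|z-z'|<\rho(z)$ and $e(\Phi^j_z)<e(\Phi_{z'})+\rho(z)$ on it. Then the error of $\Phi^j$ tends to $0$ at $Z_0$.

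We finish as in the classical covering homotopy theorem. Take a partition of unity $\lambda_j$ on $Z-Z_0$ with supports in the $O_j$, and set $s_j=s(\lambda_1(z)+\dots+\lambda_j(z))$, $s_0=0$. Let $\Psi^j_{z,s}=\Phi^j_{z,s_j}(\Phi^j_{z,s_{j-1}})^{-1}$ for $z\in O_j$, and $\Psi^j_{z,s}=\id$ otherwise. Then $\Psi^N\circ\dots\circ\Psi^1$ is a lift over $Z-Z_0$. Each factor tends to $\phi$ at $Z_0$, so the composite does.
\end{proof}

\section{Proofs of theorems \ref{main} and \ref{finite}}

Write $f^\circ:X^\circ\to Y^\circ$ for the given map. Let $Y$ be the one-point compactification of $Y^\circ$. In the product of $Y$ with the one-point compactification of $X^\circ$, let $X$ be the union of the graph of $f^\circ$ and the section $Y\times\{\infty\}$. Mark this section, and let $f:X\to Y$ be the projection. Then $X$ is compact. Each fiber has gained one point, so conditions (1) and (2) of theorem \ref{main} are unchanged. We always take $\infty\in Y$ as a vertex, so that a transport for the marked set $X$ restricts to one for $f^\circ$.

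Call a subset of $X$ {\it invariant} if it is a union of right equivalence classes. Adding invariant marks does not change right equivalence.

Let $U\subset U'$ be open subsets of $Y$ and $y\in U'-U$. For $x,x'\in X_y$ write $x\equiv x'$ if they have the same local type in $\gamma^*X$ for every arc $\gamma$ with $\gamma(0)=y$ and $\gamma(t)\in U$ for $t>0$. This relation depends on the marks in use.

\begin{lem}\label{step}
The relation $\equiv$ is definable, uniformly in $y$, and right equivalence implies it. Suppose that {\rm(E)} holds on $U$, that $B=U'-U$ is not empty, and that $\equiv$ has finitely many classes at each $y\in B$. Then, after adding marks over $B$ which are unions of $\equiv$-classes, {\rm(E)} holds on an open set $U''\subset U'$ with $\dim(U'-U'')<\dim B$.
\end{lem}

\begin{proof}
Take an adapted triangulation compatible with $U$. In the definition of $\equiv$ we can replace the $\gamma^*X$ by the cylinders $M(p)$ of the specializations from simplexes in $U$. These form a family, so Hardt triviality shows that $\equiv$ is definable. A right equivalence pulls back to every arc, so it implies $\equiv$.

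If the number of classes is always finite, it is bounded. Number the classes definably, and add as the $k$-th new mark the union over $y\in B$ of the $k$-th classes. Outside a closed subset $B'$ of $B$ of smaller dimension, the marked set $f^{-1}(B)$ is locally trivial over $B$. Set $U''=U'-B'$, and let $y\in B-B'$. For arcs from $y$ in $B$, condition (E) follows from local triviality. For arcs from $y$ into $U$ it follows from proposition \ref{ext}, applied with the old marks, because an isotopy preserving the new marks preserves the local types. At points of $U$ nothing has changed.
\end{proof}

\begin{lem}\label{over}
Suppose {\rm(E)} holds on an open set $U$ after adding invariant marks. Then over $U$ the map $f$ has no blowing-up and admits a transport. Moreover, $f^{-1}(U)$ has a finite partition into invariant sets, each meeting every fiber in at most one class. Condition {\rm(E)} holds on $U$ when these sets are used as the added marks.
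\end{lem}

\begin{proof}
Take an adapted triangulation compatible with $U$. Apply proposition \ref{lift} to $Z=U$, $g(z,s)=z$ and $Z_0=\{y\}$. It shows that every isotopy of the marked set $X_y$ extends to an isotopy of $f^{-1}(U)$ over $U$. Hence the points of an open simplex of a triangulation of $X_y$ are right equivalent. So the classes in $X_y$ are finite in number and definable.

Next let $Z=\bigcup_{\sigma\subset U}\sigma\times\sigma$ and $g((y,y'),s)=(1-s)y+sy'$. Let $Z_0$ be the diagonal, with the identity as lift. The extended lift at $s=1$ is a transport $T$.

Given $y,y'\in\sigma$, choose a homeomorphism $\eta$ of $Y$ which preserves the simplexes and sends $y$ to $y'$. The maps $T_{z,\eta(z)}$ form an automorphism of $f^{-1}(U)$ covering $\eta$. Therefore $T_{y,y'}$ carries classes onto classes. Transporting the classes of one fiber over each $\sigma$ gives the required partition.

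An isotopy of $X_y$ preserving each class preserves the marks added at first, so it extends over $U$. The extension commutes with $f$ and hence preserves all invariant sets. Pulling it back to an arc gives (E).
\end{proof}

\noindent{\it Proof of theorem \ref{main}.}
Clearly (1) implies (2). Assume (3). By Hardt triviality the sets $Z_a$, marked by the inverse images of the open simplexes, fall into finitely many isomorphism classes. An isomorphism $\eta:Z_a\to Z_b$ lifts to the pull-backs by $T_{g_a(z),g_b(\eta(z))}$. So (4) holds.

Among the open sets $U\subset Y$ on which (E) holds after adding invariant marks, choose one with $\dim(Y-U)$ as small as possible. If $U=Y$, then (1) and (3) hold by lemma \ref{over}. Assume $U\ne Y$. It remains to show that (2) fails and to construct the family of the last assertion.

Use as added marks the partition of lemma \ref{over}. By lemma \ref{step} and minimality, there is $y_0\in Y-U$ such that $\equiv$ has infinitely many classes in $F=X_{y_0}$. In particular $y_0\ne\infty$. A definable set of representatives is then uncountable. So (2) fails.

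\smallskip
{\it A moving partition.} Each specialization at $y_0$ from a simplex in $U$ partitions $F$ into finitely many local types. Since $\equiv$ has infinitely many classes, infinitely many partitions occur. By definable choice there are a simplex $\sigma\subset U$ and a family of arcs $\gamma_\theta$ from $y_0$ into $\sigma$, with $\theta$ in an interval, whose partitions are pairwise different. Shrink and rescale the ranges of $\theta$ and $t$. We can then assume that $\gamma_\theta(t)$ is continuous on $I^2$ and that the degenerations $M_\theta=\gamma_\theta^*X$ are trivialized over $\theta\in I$ as in (F).

Let $\cA_\theta$ be the finite set of closures of the local types of $M_\theta$ contained in $F$. Then $\theta\mapsto\cA_\theta$ is injective, and it is continuous for the Hausdorff metric on finite sets of compact subsets of $F$. The trivialization also shows the following.

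\smallskip\noindent
$(**)$ If $\theta(t)\to\theta$ and $0<r(t)\to0$, the degeneration over the arc $t\mapsto\gamma_{\theta(t)}(r(t))$ is isomorphic to $M_\theta$ by an isomorphism which is the identity on $F$.

\smallskip
{\it Construction of moduli.} As in Thom's example \cite{T1}, we encode a dynamical system in the special fiber. Let $W=\{(r,r\theta):r,\theta\in I\}$. For a map $\xi:I\to I$ set
$$C_\xi=\{(\gamma_{\xi(\theta)}(t),(r,r\theta)):\theta\in I,\ 0\le t\le r\le1\}\subset Y^\circ\times W.$$
Suppose $H$ is a homeomorphism of $X^\circ\times W$ covering a homeomorphism $\eta$ of $Y^\circ\times W$. Suppose that $\eta$ preserves $\{y_0\}\times W$, $\{(y_0,0)\}$ and $C_{\id}$, and carries $C_\xi$ onto $C_{\xi'}$. We claim that $\xi$ and $\xi'$ are conjugate.

The homeomorphism $H$ extends continuously to the section at infinity over $Y^\circ\times W$. Two points $(x,w)$ and $(x',w)$ are right equivalent for $f\times\id_W$ exactly when $x$ and $x'$ are so for $f$. Hence, on each fiber, $H$ carries classes onto classes.

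Fix $\theta$ and let $w=(r,r\theta)$ with $r>0$. Write $\eta(y_0,w)=(y_0,(r',r'\theta'))$, where $r'>0$. Let $H_w:F\to F$ be the restriction of $H$ over $(y_0,w)$. The map $\eta$ carries the arc $t\mapsto(\gamma_{\xi(\theta)}(t),w)$ to an arc in $C_{\xi'}$. The projection of this arc to $Y$ is as in $(**)$, with limit parameter $\xi'(\theta')$. Over these arcs $H$ is an isomorphism of degenerations, up to a renumbering of the added marks which is constant for small $t>0$. Renumbering does not affect the partition into local types. The same reasoning applies to $C_{\id}$. Thus
$$H_w(\cA_{\xi(\theta)})=\cA_{\xi'(\theta')},\qquad H_w(\cA_\theta)=\cA_{\theta'}.$$
Let $r\to0$, and let $\kappa(\theta)$ be the limit of $\theta'$. We get
$$H_0(\cA_{\xi(\theta)})=\cA_{\xi'(\kappa(\theta))},\qquad H_0(\cA_\theta)=\cA_{\kappa(\theta)}.$$
The second equation shows that $\kappa$ is continuous and injective. The same argument for $H^{-1}$ shows that it is onto. The two equations together give $\kappa\xi=\xi'\kappa$, as claimed.

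Take the tent maps $\xi_a(\theta)=a\min(\theta,1-\theta)$, $1<a\le2$. They are pairwise non-conjugate, since $\xi_a$ has topological entropy $\log a$ \cite{MS}.

Finally we turn the distinguished subsets into a base change. Let $C_1=C_2=Y^\circ\times W$, and let $C_3,\dots,C_6$ be $\{y_0\}\times W$, $\{(y_0,0)\}$, $C_{\id}$ and $C_{\xi_a}$. Fix $N>\dim C_1$. Let $D_1,\dots,D_6$ be unit balls centered at $0$ in independent linear subspaces, with $\dim D_i=iN$. Set $Z_a=\bigcup C_i\times D_i$, and let $g_a$ be the projection to $Y^\circ$.

The piece $C_i\times D_i$ is the closure of the set where the local dimension of $Z_a$ lies in $[iN,(i+1)N)$. For $i\ge2$ it meets the first piece in $C_i\times\{0\}$. Hence an equivalence of $g_a^*f^\circ$ with $g_b^*f^\circ$ restricts to a pair $(H,\eta)$ as above, and $a=b$. \qed

\medskip
\noindent{\it Proof of theorem \ref{finite}.}
We use induction on $\dim A$. So we can assume that $A$ is open in a Euclidean space, and we can discard nowhere dense subsets of $A$. Let $Y_a\subset Y^\circ$ be the fiber at $a$, and $U'\subset Y^\circ$ the inverse image of $A$. Starting from $U=\emptyset$, we apply lemma \ref{step} repeatedly, shrinking $A$ as we go. We keep the property that, for each remaining $a$, all added marks are invariant over $Y_a$ under right equivalence for $f_a$.

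At each step, for $a$ outside a nowhere dense set, every specialization $(y,p)$ from a simplex $\sigma\subset U$ with $y\in Y_a$ is the limit along an arc in $\sigma\cap Y_a$. Otherwise, for $a$ in an open set, we could choose $(y_a,p_a)$ with $y_a\in Y_a$ at distance at least $\delta(a)>0$ from all $(y,u_y)$ with $y\in\sigma\cap Y_a$. On a smaller open set $y_a$, $p_a$ and $\delta(a)$ would be continuous. But there are pairs $(y,u_y)$ arbitrarily close to $(y_a,p_a)$, and they lie over parameters close to $a$. This is a contradiction.

Discard the closure of that nowhere dense set. Then right equivalence for $f_a$ implies $\equiv$ over $Y_a$. The set of $a$ for which $\equiv$ has infinitely many classes at some point of $Y_a$ is definable, and these $f_a$ have blowing-up. Remove this set and its frontier from $A$. Over the rest, lemma \ref{step} applies, and its new marks have the required invariance.

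After finitely many steps (E) holds on all of $U'$. By lemma \ref{over}, $f^\circ$ has no blowing-up over $U'$. Hence none of the remaining $f_a$ has blowing-up. They are the pull-backs by the inclusions $Y_a\to U'$, so they have finitely many types by theorem \ref{main}. \qed

\section{Proof of theorem \ref{tri}}

We will imbed $X$ so that theorem \ref{shiota} applies, using the following criterion.

\begin{lem}\label{thom}
Let $Y$ be a locally closed union of open cells of a finite complex of convex polytopes in $\R^n$. Let $X\subset Y\times\R^m$ be locally closed, $f$ the projection, $\pi$ a linear function on $\R^n$ and $c>0$. Assume that for each $a\in X$, and each $\xi\in\ker\pi$ tangent to the open cell containing $f(a)$, there is a smooth vector field near $a$ such that
\begin{enumerate}
\item its local flow preserves $X$, the part of $X$ over each cell, and $\pi$;
\item its value at $a$ is a lift of $\xi$ of length at most $c|\xi|$.
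\end{enumerate}
Then $f$ is triangulable.
\end{lem}

\begin{proof}
Define $X^d$ by downward induction, starting from $X^{n+m}=X$. Let $S_d$ be the set of points near which $X^d$ is a $C^2$ manifold of dimension $d$, lies over one open cell, has $\pi$ of constant rank, and satisfies Whitney's condition $(b)$ and Thom's condition $(a_\pi)$ with respect to all $S_e$, $e>d$. Set $X^{d-1}=X^d-S_d$. Conditions $(b)$ and $(a_\pi)$ hold outside a subset of smaller dimension \cite{L1,L2}, so $\dim X^{d-1}<d$. The components of the $S_d$ form a Whitney stratification. It is defined by local conditions, so the flows in (1) preserve it.

Let $c_1,\dots,c_k$ be the values of $\pi$ on the strata where it is constant. Subdivide the cells by the sets $\pi=c_i$, and repeat the construction. The hypotheses persist, and the $S_d$ do not change off these levels. Let $S$ be a stratum over an open cell $\omega$. By (1) and (2), $df(TS)$ contains $T\omega\cap\ker\pi$. If $\pi$ is not constant on $\omega$, it has rank one on $S$. Hence $S\to\omega$ is a submersion.

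Let $a_k\in S$ tend to a point $b$ of another stratum, and let $v$ be tangent to that stratum at $b$ with $df(v)=0$. By $(a_\pi)$, along a subsequence there are $v_k\in T_{a_k}S$ with $v_k\to v$ and $\pi(df(v_k))=0$. Since $df(v_k)\to0$, (1) and (2) give lifts $h_k\in T_{a_k}S$ of $df(v_k)$ with $h_k\to0$. The vectors $v_k-h_k$ are tangent to the fibers and tend to $v$. So $f$ is a Thom map.

A locally closed set becomes closed when we pass to the graph of $1/\rho$, where $\rho$ is a $C^2$ function vanishing exactly on its frontier. Do this for $X$ and $Y$, and apply theorem \ref{shiota}.
\end{proof}

\noindent{\it Proof of theorem \ref{tri} (1).}
Let $f$ be the restriction of a simplicial map. A point over $\sum t_iv_i$, with all $t_i>0$, is uniquely of the form $\sum t_ix_i$, where the $x_i$ lie in one simplex and $x_i$ lies over the vertex $v_i$. The formula $\sum t_ix_i\mapsto\sum t'_ix_i$ preserves open simplexes and defines a flat transport.

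Conversely let $T$ be a flat transport, with $Y$ a union of open simplexes of a complex $K$. Add the section at infinity to $X$ as in section 5, without compactifying $Y$. The map becomes proper, with bounded fibers in some $\R^m$. The transport extends because $T$ and $T^{-1}$ are both continuous.

For each open simplex $\sigma\subset Y$, let $F_\sigma$ be the fiber over the barycenter $\hat\sigma$. If $y,y'\in\sigma$ tend to the same point of $Y$, then $|T_{y,y'}-\id|\to0$. By flatness, $T_{\hat\sigma,y}$ therefore extends continuously to $y\in\overline\sigma\cap Y$. For a face $\tau\subset Y$ of $\sigma$, let $p_{\sigma\tau}:F_\sigma\to F_\tau$ be its value at $\hat\tau$. By flatness and continuity, its value at $y\in\tau$ is $T_{\hat\tau,y}p_{\sigma\tau}$. Letting $y$ tend to the barycenter of a face $\upsilon\subset Y$ of $\tau$, we get $p_{\tau\upsilon}p_{\sigma\tau}=p_{\sigma\upsilon}$.

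Let $t_\tau$, $\tau\in K$, be the barycentric coordinates of the barycentric subdivision. For $y\in\sigma$ and $l\in F_\sigma$, send the point $T_{\hat\sigma,y}(l)$ to
$$(t_\tau,z_\tau)_{\tau\in K},\qquad t_\tau=t_\tau(y),\quad z_\tau=t_\tau(y)\,p_{\sigma\tau}(l).$$
Here $z_\tau=0$ unless $\tau$ is a face of $\sigma$ contained in $Y$. The relations just proved show that this map is continuous. It is injective because $t_\sigma(y)>0$. It is an imbedding because it commutes with the projections and $X$ is proper over $Y$.

The image, the section at infinity and the open simplexes of the subdivision are invariant under the transformations
$$(t_\tau,z_\tau)_\tau\longmapsto(c_\tau t_\tau,c_\tau z_\tau)_\tau\big/\textstyle\sum c_\upsilon t_\upsilon,\qquad c_\tau>0.$$
Their generators lift a vector $(\xi_\tau)$ tangent to an open simplex to the vector $(\xi_\tau,\xi_\tau p_{\sigma\tau}(l))$, and the $p_{\sigma\tau}$ are bounded. Remove the section at infinity and apply lemma \ref{thom} with $\pi=0$. \qed

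\medskip
For the rest of the paper assume that $f^\circ$ has no blowing-up, and let $f:X\to Y$ be its compactification. By section 5 we can add marks so that (E) holds everywhere. Fix an adapted triangulation $K$ and a transport $T$ over it.

\begin{lem}\label{cone}
Let $\tau$ be a proper open face of an open simplex $\sigma$ of $K$. Let $\Delta'\subset\overline\tau$ be a closed simplex meeting $\tau$, let $b\in\sigma$, and set $\Delta=b*\Delta'$. Let $v_y:F\to X_y$, $y\in\Delta'$, be a continuous family of maps which are isomorphisms for $y\in\tau$. Then there are a map $p:L\to F$ and a continuous family $w_y:L\to X_y$, $y\in\Delta$, such that $w_y=v_yp$ on $\Delta'$ and $w_y$ is an isomorphism off $\Delta'$.
\end{lem}

\begin{proof}
Write $[y,r]=(1-r)y+rb$ and fix $y_*\in\Delta'\cap\tau$. Let $a_r:L\to X_{[y_*,r]}$ be a convergent trivialization, and set $p=v_{y_*}^{-1}a_0$. Apply proposition \ref{lift} to
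$$Z=(\Delta'\cap\tau)\times I,\qquad g((y,r),s)=[(1-s)y_*+sy,\,r],$$
with the lift $v_{(1-s)y_*+sy}v_{y_*}^{-1}$ over $r=0$. Composing with $a_r$, we get a continuous family $\hat w_{y,r}:L\to X_{[y,r]}$ on $Z$. It consists of isomorphisms for $r>0$, and $\hat w_{y,0}=v_yp$. Choose a continuous function $\epsilon:\Delta'\cap\tau\to(0,1)$ such that
$$|\hat w_{y,r}-v_yp|\le\dist(y,\Delta'-\tau)\quad\text{for }r\le\epsilon(y).$$
For $z=[y,r]$ with $y\in\Delta'$ and $r>0$, set
$$y'=(1-r)y+ry_*\in\tau,\qquad r'=r\epsilon(y'),\qquad w_z=T_{[y',r'],z}\circ\hat w_{y',r'}.$$
Let $z\to y_0\in\Delta'$. Then $[y',r']\to y_0$, so the first factor tends to the identity. The second tends to $v_{y_0}p$, by continuity of $\hat w$ if $y_0\in\tau$ and by the choice of $\epsilon$ otherwise.
\end{proof}

\noindent{\it Proof of theorem \ref{tri} (2).}
Let $\Delta=\hat\sigma_0*\dots*\hat\sigma_k$ be a simplex of the barycentric subdivision of $K$, with $\dim\sigma_i$ increasing, and set $\Delta^i=\hat\sigma_0*\dots*\hat\sigma_i$. Repeated use of lemma \ref{cone} gives continuous families $w^i_y:L_i\to X_y$ on $\Delta^i$. They are isomorphisms off $\Delta^{i-1}$ and satisfy $w^i_y=w^{i-1}_yp_i$ on $\Delta^{i-1}$. For $y,y'$ in an open face with last vertex $\hat\sigma_i$, take the isomorphism $w^i_{y'}(w^i_y)^{-1}$. By these relations and the compactness of the $L_i$, this is continuous in $(y,y',x)$. So it is a flat transport over $\Delta$. Restrict it to $f^\circ$ and apply (1). \qed

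\medskip
\noindent{\it Proof of theorem \ref{tri} (3).}
A triangulable map has no blowing-up, by (1) and theorem \ref{main}. For the converse, we first construct for each open triangle $\sigma$ of $K$ a continuous family $w_y:L_\sigma\to X_y$, $y\in\overline\sigma$, consisting of isomorphisms over $\sigma$.

For each open edge $e$ of $\sigma$, take a trivialization over $e$ which is convergent at both ends. Lemma \ref{cone} gives a family $w^e$ on the triangle $\hat\sigma*\overline e$. Composing with fixed isomorphisms, we can assume that the three families have the same source $L_\sigma$ and agree at $\hat\sigma$.

Let $e,e'$ have the common vertex $v$, and set $y_t=(1-t)v+t\hat\sigma$. The sets
$$\{(l,l')\in L_\sigma^2:w^e_{y_t}(l)=w^{e'}_{y_t}(l')\},\qquad0<t\le1,$$
form a trivial family with fiber $L_\sigma$. Take a convergent trivialization $(a_t,a'_t)$ of it, normalized by $a_1=a'_1=\id$. Replace $w^e_y$ and $w^{e'}_y$ by $w^e_ya_{1-t_v(y)}$ and $w^{e'}_ya'_{1-t_v(y)}$, where $t_v$ is the barycentric coordinate of $v$ in the two small triangles. The two families now agree on $v*\hat\sigma$, and nothing has changed on the other two segments from $\hat\sigma$ to the vertices. Doing this at each vertex gives $w$.

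Let $\Gamma$ be the $1$-skeleton of $K$. Then $X$ is obtained from $f^{-1}(\Gamma)$ by attaching each $\overline\sigma\times L_\sigma$ along $\partial\sigma\times L_\sigma$ by $w$. Take linearly independent vectors $\epsilon_\sigma$ in a new Euclidean space, one for each triangle. Let $X^*$ consist of the points
$$\begin{array}{ll}
(y,0;\ x,0),&y\in\Gamma,\ x\in X_y,\\[2pt]
(y,r\epsilon_\sigma;\ (1-r)w_y(l),\,rl),&y\in\partial\sigma,\ r\in I,\ l\in L_\sigma,\\[2pt]
(y,\epsilon_\sigma;\ 0,l),&y\in\overline\sigma,\ l\in L_\sigma.
\end{array}$$
It projects to the cell complex
$$Y^*=(\Gamma\times0)\cup\bigcup_\sigma\big((\partial\sigma\times[0,\epsilon_\sigma])\cup(\overline\sigma\times\epsilon_\sigma)\big).$$
Here each triangle has been replaced by a disc with the same boundary, and the attaching maps are the same. So $X^*\to Y^*$ has the same topological type as $f$, with the points at infinity corresponding.

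Let $\pi$ be a linear function of $y$ which is not constant on any edge of $K$. A non-zero vector in $\ker\pi$ tangent to an open cell of $Y^*$ is of one of two kinds. It may be tangent to $\sigma\times\epsilon_\sigma$, and then translation lifts it. Otherwise it is a multiple of $\epsilon_\sigma$ at a point with $0<r<1$. Write $(z,z')$ for the last two coordinates. The vector field
$$\Big(0,\epsilon_\sigma;\ -\frac z{1-r},\ \frac{z'}r\Big)$$
preserves $X^*$, the cells and $\pi$ near such a point. Its value $(0,\epsilon_\sigma;-w_y(l),l)$ is bounded. Both kinds of flow preserve the section at infinity. Remove this section and the vertex $(\infty,0)$ of $Y^*$. By lemma \ref{thom}, $f^\circ$ is triangulable. \qed

\end{document}
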